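\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{{\cal C}}
\newcommand{\HH}{{\cal H}}
\newcommand{\EE}{{\cal E}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE The sum over contours for temperature correlations\\[4pt]
of the Bose gas at finite coupling}

\vspace{25pt}

\parbox{12cm}{\small We study the generating function of the number of particles in an interval of length $x$ for the one-dimensional Bose gas with finite repulsion. Its complete large $x$ asymptotic expansion is proved for every coupling, positive temperature and chemical potential. The exponents come from the Yang--Yang equation on deformed contours, and the amplitudes are ratios of Fredholm determinants, as predicted by Kozlowski, Maillet and Slavnov. Degenerate terms are limits of sums of such terms. The results are applied to the emptiness formation probability and to the density correlation function.}

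\vspace{15pt}

Keywords: Bose gas, Yang--Yang equation, Fredholm determinant, asymptotic expansion
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The one-dimensional Bose gas \cite{LL} on a ring of length $L$ has the Hamiltonian
\[
{\bf H}=-\sum_{j=1}^N\partial_{x_j}^2+2c\sum_{j<k}\delta(x_j-x_k)-hN,\qquad c>0 .
\]
Let $Q_x$ be the number of particles in $[0,x]$. Its distribution at temperature $T$, and with it the density correlation function, is encoded in
\begin{equation}\label{G}
G(x)=\lim_{L\to\infty}\frac{\tr\bigl(\kappa^{Q_x}e^{-{\bf H}/T}\bigr)}{\tr e^{-{\bf H}/T}},\qquad \kappa\in\mathbb C .
\end{equation}

At $c=\infty$ the model reduces to free fermions, and $G(x)$ is the Fredholm determinant of an operator with a generalized sine kernel on the real axis. Its leading asymptotics was found in \cite{IIK}. Slavnov \cite{S} obtained the complete expansion and gave it a remarkable form: all the terms are values of one functional on different deformations of the real axis.

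For $c<\infty$, Kozlowski, Maillet and Slavnov \cite{KMS} applied this result term by term to a series of multiple integrals for $G(x)$, following \cite{KKMST}, and resummed the outcome. They again found a sum over contours, each contour now carrying its own solution of the Yang--Yang equation. Their derivation assumes that the series converges, exchanges summation with asymptotic expansion, and is restricted to temperatures below an unspecified threshold. The same correlation lengths arise in a formal continuum limit of the quantum transfer matrix of the $XXZ$ chain \cite{SBGK,PK}. On the rigorous side, the Yang--Yang formula for the pressure \cite{YY} was proved in \cite{DLP}, and the transfer matrix method was justified for the $XXZ$ chain at high temperature in \cite{GGKS}. To our knowledge the expansion of \cite{KMS} has not been proved for any finite $c$.

We prove it here to all exponential orders, with no restriction on $c$, $T$, $h$ or $\kappa$. The statement needs one amendment. Solutions may collide or fail to admit a contour, and the corresponding terms are then limits of sums of the predicted ones. The expansion is asymptotic; we do not claim that the infinite sum converges.

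Instead of constructing a transfer matrix, we insert integrable point defects into the ring and prove that the partition function grows at most exponentially with their number. The insertions then generate a commutative Banach algebra. A quantum Wronskian relation holds in this algebra, so Gelfand theory shows that every exponent comes from a solution of the Yang--Yang equation. The amplitudes follow by analytic continuation from small fugacity, where the resummation of \cite{KMS} is needed only as an identity of formal series.

Several ingredients are adapted from earlier work. The defects are the blocks of the discrete self-trapping chain \cite{KSS}, and they play the part of the $Q$-operators of \cite{BLZ}. The Wronskian form of a Yang--Yang type equation appears for the Toda chain in \cite{KT}. Our sum over permutations is a periodic version, with defects, of the formula in \cite{TW}. Reaching excited states by analytic continuation is an idea of \cite{DT}.

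Section~\ref{S2} states the results. Section~\ref{S3} describes the solutions of the Wronskian equation, and section~\ref{S4} contains the main estimate. The expansion is proved in section~\ref{S5}, the amplitudes are computed in section~\ref{S6}, and section~\ref{S7} gives two applications.

\section{Notations and main theorems\label{S2}}

We write
\[
g^\pm(\lambda)=g(\lambda\pm ic),\qquad K(\lambda)=\frac{2c}{\lambda^2+c^2},\qquad w_0(\lambda)=e^{(h-\lambda^2)/T}.
\]
A {\it weight} is an entire function satisfying $|w(u+iy)|\le Ce^{-\beta_1u^2+\beta_2y^2}$ for some $C,\beta_1,\beta_2>0$. The weights form a vector space $\EE$.

A {\it solution} for the weight $w$ is a pair $a=(a_+,a_-)$ of entire functions such that $a_\pm\to1$ at infinity in every half-plane $\pm\Im\lambda\ge-A$, and
\begin{equation}\label{W}
a_+a_-=1+Y_a,\qquad Y_a=w\,a_+^+a_-^- .
\end{equation}
We denote by $w_a$ the weight to which $a$ belongs. For large $A$, Cauchy's formula gives
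\begin{equation}\label{Cauchy}
a_\pm(\lambda)=1\pm\frac1{2\pi i}\int\limits_{\RR\mp iA}\frac{Y_a(\mu)}{a_\mp(\mu)}\,\frac{d\mu}{\mu-\lambda},
\qquad \pm\Im\lambda>-A .
\end{equation}
Hence $a_\pm=1\mp iE_a/\lambda+O(\lambda^{-2})$, where $E_a=-\frac1{2\pi}\int_{\RR-iA}Y_a/a_-$. We call $E_a$ the energy of $a$.

A {\it contour} is a smooth simple curve $\CC$ which coincides with $\RR$ outside a bounded set, and such that $\CC+ic$ lies above $\CC$. It is a contour {\it of} $a$ if the zeros of $a_+$ lie below it and those of $a_-$ above it. In that case \eqref{W} is a Wiener--Hopf factorization on $\CC$, and
\begin{equation}\label{YY}
Y_a(\lambda)=w(\lambda)\exp\int_\CC K(\lambda-\mu)\log\bigl(1+Y_a(\mu)\bigr)\frac{d\mu}{2\pi},
\qquad E_a=-\int_\CC\log(1+Y_a)\frac{d\mu}{2\pi}.
\end{equation}
This is the Yang--Yang equation on $\CC$. Conversely, if \eqref{YY} holds with $\log(1+Y)\in L^1\cap C_0(\CC)$, then the Wiener--Hopf factors of $1+Y$ satisfy \eqref{W}. The formula
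\begin{equation}\label{ext}
a_\mp=(1+w\,a_+^+a_-^-)/a_\pm
\end{equation}
continues them, in steps of $c$, to a solution. If $w\ge0$ on $\RR$, there is a solution with $\CC=\RR$ and $Y\ge0$ \cite{YY}. We denote it by $b$. For $w=w_0$ the pressure of the gas is $-E_b$ \cite{DLP}.

For two solutions $a,a'$ with a common contour $\CC$ we set $D_{aa'}={\det}_\CC(I+V_{aa'})$, where
\begin{equation}\label{V}
V_{aa'}(\lambda,\mu)=\frac1{2\pi i}\,\frac{a_+(\lambda+ic)\,a'_-(\lambda-ic)}{a_+(\lambda)\,a'_-(\lambda)}
\left[\frac{w_{a'}(\lambda)}{\lambda-\mu+ic}-\frac{w_a(\lambda)}{\lambda-\mu-ic}\right].
\end{equation}
In particular $D_{aa}={\det}_\CC(I-\vartheta_aK/2\pi)$, where $\vartheta_a=Y_a/(1+Y_a)$ is the Fermi weight.

In the theorems below $c,T>0$, $h\in\RR$ and $\kappa\in\mathbb C$ are arbitrary. The solution $b$ belongs to $w_0$, while $a$ runs over the solutions for $\kappa w_0$. We put $p_a=E_a-E_b$.

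\begin{thm}\label{T1}
The limit \eqref{G} exists. For every real $R$ only finitely many solutions have $\Re p_a\le R$. There are polynomials $B_a(x)$, independent of $R$, such that
\begin{equation}\label{main}
G(x)=\sum_{\Re p_a\le R}B_a(x)\,e^{-xp_a}+O\bigl(e^{-Rx}\bigr),\qquad x\to\infty .
\end{equation}
\end{thm}

The proof is completed in section~\ref{S5}. Call $a$ {\it regular} if $a$ and $b$ have a common contour and $D_{aa}\ne0$.

\begin{thm}\label{T2}
If $a$ is regular, then $B_a$ is the constant
\begin{equation}\label{B}
B_a=\frac{D_{ab}D_{ba}}{D_{aa}D_{bb}}\,
\exp\int_\CC\!\int_\CC\left[\frac{\nu(\lambda)\nu(\mu)}{(\lambda-\mu_+)^2}-\frac{\nu(\lambda)\nu(\mu)}{(\lambda-\mu-ic)^2}\right]d\lambda\,d\mu,
\qquad \nu=\frac{-1}{2\pi i}\log\frac{1+Y_a}{1+Y_b}.
\end{equation}
Here $\mu_+$ denotes the boundary value from above $\CC$, and $\nu$ vanishes at infinity.
\end{thm}

\begin{thm}\label{T3}
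For every solution $a$ there are pairs of proportional weights, converging to $(\kappa w_0,w_0)$ in a finite-dimensional subspace of $\EE$, for which all solutions close to $a$ are regular. The term $B_a(x)e^{-xp_a}$ is the limit of the sum of their terms, computed by \eqref{B}.
\end{thm}

In Theorem~\ref{T3} the solution $b$ is continued along with its weight. Both theorems are proved in section~\ref{S6}.

{\sl Remark.} Formula \eqref{B} is the functional produced by the resummation of \cite{KMS}. We have written its determinants on the contour itself, as was done for the $XXZ$ chain in \cite{DGK}. Formally, at $c=\infty$ the four determinants equal $1$ and \eqref{main} becomes the sum over contours of \cite{S}.

{\sl Remark.} A common contour exists exactly when there is no {\it resonance}, that is, no zero $s$ of $a_+b_+$ and zero $s'$ of $a_-b_-$ with $s-s'\in ic\,\mathbb Z_{\ge0}$. Necessity is clear. For sufficiency, only the finitely many zeros in some strip matter. Apply an $ic$-periodic horizontal diffeomorphism that gives different real parts to zeros which are not congruent modulo $ic$. The two sets of zeros can then be separated by the graph of a function.

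\section{Solutions of the Wronskian equation\label{S3}}

From now on the weights range over a bounded set in a finite-dimensional subspace of $\EE$, and constants are uniform on this set.

\begin{lemma}\label{L1}
Let $a_+$ and $a_-$ be holomorphic near the closed upper and lower half-planes respectively, with $a_\pm\sim\lambda^{\pm q}$ there for some $q\in\mathbb Z$. Suppose that \eqref{W} holds on $\RR$ and that $|a_+(iy)a_-(-iy)|=1-2\Re E/y+o(1/y)$ as $y\to+\infty$. Then, with $M$ independent of $a$,
\begin{equation}\label{apr}
|a_+^+a_-^-|\le M\ \mbox{ on }\RR,\qquad \sum|\Im s|\le\Re E+M,
\end{equation}
where $s$ runs over the zeros of $a_\pm$ in the respective half-planes. If $w\ge0$ on $\RR$, then $\Re E>E_b$ unless $a=b$.
\end{lemma}

{\sl Proof.} The function $g(\lambda)=a_+(\lambda)\overline{a_-(\bar\lambda)}$ tends to $1$ in the upper half-plane, and $|g|=|1+Y|$ on $\RR$. Put $v=\log|a_+^+a_-^-|$. The Poisson--Jensen formula at $\lambda+ic$, and at $iy\to i\infty$, gives
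\begin{equation}\label{PJ}
v\le\frac1{2\pi}K*\log(1+|w|e^v),\qquad \Re E=\sum|\Im s|-\frac1{2\pi}\int_\RR\log|1+Y| .
\end{equation}
Let $m=\sup v<\infty$. Then $\sup K*\log(e^{-m}+|w|)\ge0$. For large $m$ the logarithm is bounded above, and it is less than $-m/2$ outside an interval of length $C\sqrt m$. Every translate of $K$ has mass at least $C'/\sqrt m$ outside such an interval. Hence $m$ is bounded, and \eqref{apr} follows.

Let $w\ge0$, and let $v_b$ be the function $v$ for $b$. It satisfies the first relation of \eqref{PJ} with equality. If $m=\sup(v-v_b)$ were positive, subtraction would give $m\le m\sup Y_be^m/(1+Y_be^m)<m$. Thus $|Y|\le Y_b$ and $\Re E\ge E_b$. Equality forces $Y=Y_b$ and the absence of zeros, and then $a=b$ by Liouville's theorem. \qed

\medskip
Fix $R_0$, and a positive $A_0>R_0+M+1$. If $\Re E_a\le R_0$, then $a_\pm\ne0$ for $\pm\Im\lambda\ge A_0-1$. Let $\HH=\HH_+\oplus\HH_-$ be the Hardy space $H^2$ of the strip $|\Im\lambda|<A_0$, where $\HH_\pm$ are the Hardy spaces of the half-planes $\pm\Im\lambda>-A_0$. Let $P_\pm$ be the Cauchy projections along $\RR\mp iA_0$.

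We identify $a$ with $\alpha=(a_+-1,a_--1)\in\HH$. Then \eqref{W} reads ${\cal F}(w,\alpha)=0$, where ${\cal F}$ takes values in $\HH$ and is a continuous polynomial of degree two in $\alpha$. By \eqref{ext}, every zero of ${\cal F}$ close to a solution with $\Re E\le R_0$ is again a solution.

For any two such solutions $a,b$ define operators on $\HH$ by
\[
{\cal M}_{ab}\phi=b_-\phi_++a_+\phi_--w_b\,b_-^-\phi_+^+-w_a\,a_+^+\phi_-^-,\qquad
{\cal N}_{ab}\psi=P_+(\psi/b_-)+P_-(\psi/a_+).
\]
Note that ${\cal M}_{aa}=\partial_\alpha{\cal F}$. We call $a$ {\it nondegenerate} if this operator is invertible. For functions $g_\pm$ which are holomorphic and zero-free above and below $\CC$ respectively, and equal to $1+O(1/\lambda)$, put
\[
{\cal R}(g_+,g_-)=\exp\Bigl(-\frac1{2\pi i}\int_\CC\log g_-\;d\log g_+\Bigr).
\]

\begin{lemma}\label{L2}
The operator ${\cal N}_{ab}$ is invertible, and ${\cal N}_{ab}{\cal M}_{ab}-I$ is of trace class. If $a$ and $b$ have a common contour, then $J_{ab}:=\det({\cal N}_{ab}{\cal M}_{ab})={\cal R}(a_+,b_-)D_{ab}$.
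\end{lemma}

{\sl Proof.} The operator ${\cal N}_{ab}$ is injective by Liouville's theorem, and it maps $P_+(b_-\phi_+)+P_-(a_+\phi_-)$ to $\phi$. Put ${\cal K}={\cal N}_{ab}{\cal M}_{ab}-I$. Since $a_+=(1+Y_a)/a_-$,
\[
({\cal K}\phi)_+=P_+\Bigl[\frac1{b_-}\Bigl(\frac{Y_a}{a_-}\phi_--w_b\,b_-^-\phi_+^+-w_a\,a_+^+\phi_-^-\Bigr)\Bigr],
\]
and there is a symmetric formula for $({\cal K}\phi)_-$. The integrand decreases rapidly, and the line of integration can be lowered by any amount less than $c$. So ${\cal K}$ is an absolutely convergent integral of rank one operators.

The same holds on $L^2(\CC)$, with the Cauchy projections of $\CC$. In either space, each application of ${\cal K}$ enlarges the domains of holomorphy of $\phi_\pm$ by the shift $\mp ic$. Root vectors for nonzero eigenvalues are therefore entire and lie in both spaces. Hence the two determinants agree.

On $L^2(\CC)$ we have ${\cal M}_{ab}=a_+b_-(I+V_{ab}){\cal M}_0$, where ${\cal M}_0\phi=\phi_+/a_++\phi_-/b_-$. Thus
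\[
J_{ab}=D_{ab}\det({\cal N}_{ab}\,a_+b_-{\cal M}_0)=D_{ab}\det(P_+gP_+g^{-1}P_+),\qquad g=a_+/b_- .
\]
The last operator is the multiplicative commutator of the Toeplitz operators with symbols $1/b_-$ and $a_+$. By the Pincus--Helton--Howe formula $\det(e^Xe^{X'}e^{-X}e^{-X'})=e^{\tr[X,X']}$, its determinant is ${\cal R}(a_+,b_-)$. \qed

\medskip
Thus $\partial_\alpha{\cal F}$ is Fredholm of index zero, and a solution with a contour is nondegenerate exactly when $D_{aa}\ne0$. For $w=zw_0$ with $z\ge0$, the solution $b$ is nondegenerate because $0\le\vartheta_b\le\sup\vartheta_b<1$. By the implicit function theorem and the uniqueness contained in Lemma~\ref{L1}, it is analytic in $z$.

Put ${\cal R}_{ab}={\cal R}(a_+^+,b_-)$. Integrating over $\lambda$ in \eqref{B} and using Lemma~\ref{L2}, we bring that formula to the form
\begin{equation}\label{B2}
B_a=\frac{J_{ab}J_{ba}}{J_{aa}J_{bb}}\cdot\frac{{\cal R}_{aa}{\cal R}_{bb}}{{\cal R}_{ab}{\cal R}_{ba}} .
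\end{equation}
In ${\cal R}_{ab}$ the contour can be lowered to a horizontal line near $\RR-iA_0$. This produces the factor $\prod b_-(s)$, taken over the zeros $s$ of $a_+^+$ above that line. So all eight factors in \eqref{B2} are holomorphic along holomorphic families of solutions, whether or not a contour exists.

\begin{lemma}\label{L3}
If $w_n\to w$, then any sequence of solutions for $w_n$ with $\Re E\le R_0$ has a subsequence which converges in $\HH$, together with its energies, to a solution for $w$. For a fixed weight there are finitely many solutions with $\Re E\le R_0$.
\end{lemma}

{\sl Proof.} Equation \eqref{W} keeps its form under $\lambda\mapsto\lambda+iy$. So Lemma~\ref{L1} gives $|Y_n|\le C|w_n|$ in every horizontal strip, and we may assume that $Y_n\to Y$. Choose $y>A_0$ with $1+Y\ne0$ on $\RR\pm iy$.

The zeros $s_j$ of $a_-$ below $\RR+iy$ are among the zeros of $1+Y_n$ in $|\Im\lambda|<y$. They are therefore bounded in number and position, and we may assume that they converge. Fix a point $\lambda_0$ above this line. Then $a_+$ is the upper Wiener--Hopf factor of $(1+Y_n)\prod_j(\lambda-\lambda_0)/(\lambda-s_j)$ on $\RR+iy$. Hence $1/a_+$ converges uniformly on $\RR+i(y+1)$. The same argument applies to $a_-$, and \eqref{Cauchy} proves the first statement.

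Since ${\cal F}$ is Fredholm, the solutions locally form a finite-dimensional analytic set, on which $E$ is holomorphic. If there were infinitely many with $\Re E\le R_0$, some would be non-isolated. Minimize $\Re E$ over these. By the maximum principle $E$ is constant near each minimizer, so the minimizers form a compact analytic set without isolated points. On such a set the functions $a\mapsto a_\pm(\lambda)$ are locally constant. This is a contradiction. \qed

\section{The partition function with defects\label{S4}}

\subsection{Bethe vectors}

Let $f(\lambda,\mu)=(\lambda-\mu+ic)/(\lambda-\mu)$ and $S(\lambda)=(\lambda-ic)/(\lambda+ic)$. A {\it chain} is an ordered sequence of blocks of the following kinds. The last three are single points.
\[
\begin{array}{l|ccc}
\mbox{block}&\mbox{factor}&u&\tilde u\\ \hline
\mbox{segment of length }\ell& e^{i\ell\lambda}&1&1\\
\zeta\mbox{-defect}&\lambda-\zeta&1&-i/(\lambda-\zeta)\\
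\zeta'\mbox{-defect}&1/(\lambda-\zeta')&i/(\lambda-\zeta')&1\\
\mbox{site}&(\lambda-\zeta)/(\lambda-\zeta')&1/(\lambda-\zeta')&1/(\lambda-\zeta)
\end{array}
\]
A factor may be multiplied by a nonzero constant. Let $\Theta_x$ be the product of the factors to the left of the position $x$, and put $\phi_x=u\Theta_x$, $\tilde\phi_x=\tilde u/\Theta_x$. For $x_1\le\dots\le x_N$ define
\[
\psi=\sum_{\sigma\in S_N}\prod_{j<k}f(\lambda_{\sigma j},\lambda_{\sigma k})\prod_j\phi_{x_j}(\lambda_{\sigma j}),\qquad
\tilde\psi=\sum_{\sigma\in S_N}\prod_{j<k}f(\lambda_{\sigma k},\lambda_{\sigma j})\prod_j\tilde\phi_{x_j}(\lambda_{\sigma j}).
\]
We integrate over positions with Lebesgue measure on the segments. A group of $k$ particles at one point has weight $1/k!$, multiplied by $\prod_{j=0}^{k-1}(jc-i\zeta+i\zeta')$ if the point is a site.

Cut the chain into two consecutive parts with total factors $\Theta_1,\Theta_2$. Put $\Theta=\Theta_1\Theta_2$, let $z(x)=z_i$ on part $i$, and set
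\[
\Phi_N(\lambda)=\frac{\int\psi\,\tilde\psi\,\prod_jz(x_j)\,dx}{\prod_{j\ne k}f(\lambda_j,\lambda_k)},\qquad
e^{i\xi_j(\lambda)}=\Theta(\lambda_j)\prod_{k\ne j}S(\lambda_j-\lambda_k).
\]
The Bethe equations are $e^{i\xi_j}=1$.

Segments and sites are the continuous and lattice nonlinear Schr\"odinger models, and defects are the limits $\zeta'\to\infty$ and $\zeta\to\infty$ of a site. The functions $\psi,\tilde\psi$ are their algebraic Bethe vectors. We use two standard facts \cite{Kor,IK,KBI}.
\begin{itemize}
\item[(a)] For distinct $\lambda_j$, the function $\Phi_N$ is a universal polynomial in $z_i$, $\Theta_i^{\pm1}(\lambda_j)$ and $\Theta_i'(\lambda_j)$, with coefficients rational in $\lambda$. It does not change when $\Theta_i$ is multiplied by a constant.
\item[(b)] If $z_1=z_2=1$ and distinct $\lambda_j$ solve the Bethe equations, then $\Phi_N=\det\xi'$, where $\xi'=(\partial\xi_j/\partial\lambda_k)$.
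\end{itemize}

\subsection{The main estimate}

Introduce {\it letters} $\sU(\ell,\varphi)$ and $\sT(\zeta,\zeta')$, with the factors $e^{i\varphi+i\ell\lambda}$ and $e^{2i\lambda}(\lambda-\zeta)/(\lambda-\zeta')$ respectively. Their parameters range over the convex domains
\[
\tfrac12<\Re\ell<4,\quad|\Im\ell|<\epsilon,\quad|\Im\varphi|<1;\qquad
\Omega_A=\{\Im\zeta>-A,\ \Im\zeta'<A,\ |\zeta-\bar\zeta'|<2A\}.
\]
A letter is {\it real} if $\ell,\varphi\in\RR$, or if $\zeta'=\bar\zeta$ and $\Im\zeta>0$. For sufficiently large $|\zeta|$ we also use the linear combination
\begin{equation}\label{Rl}
\sR(\zeta,\zeta')=|\zeta|^{3/2}\Bigl[\sT(\zeta,\zeta')-\sU\Bigl(2+\frac i\zeta-\frac i{\zeta'},\,-i\log\frac\zeta{\zeta'}\Bigr)\Bigr].
\end{equation}

Given two words $\sS_1,\sS_2$, let $\Theta_1$ and $\Theta_2$ be the products of the factors in $\sS_1$ and in $\sU(1,0)\sS_2$. Let $n\ge1$ be the total number of these letters. For real words define
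\begin{equation}\label{Z}
Z(\sS_1,\sS_2)=\sum_{N\ge0}Z_N,\qquad Z_N=\sum_{\{\lambda\}}\frac{\Phi_N(\lambda)}{\det\xi'(\lambda)}\prod_{j=1}^Nw(\lambda_j),
\end{equation}
where $\{\lambda\}$ runs over the sets of $N$ distinct real Bethe roots.

By (a), real words can be realized by segments and sites, and then $\tilde\psi=\bar\psi$. By (b), the ratio in \eqref{Z} is then the expectation of $\prod z(x_j)$ in a normalized vector. For words in the letters $\sU(\ell,0)$ these vectors form an orthonormal eigenbasis of ${\bf H}$ \cite{Dor}. So both traces in \eqref{G} are values of $Z$.

\begin{prop}\label{P}
Let $z_1,z_2$ be bounded, let $A>1$, and let $\epsilon$ be small. Then $Z$ extends holomorphically to all values of the parameters of the letters. It is holomorphic in $(z_1,z_2,w)$, and
\begin{equation}\label{bound}
|Z(\sS_1,\sS_2)|\le C_0^{\,n}
\end{equation}
for all words in $\sU,\sT,\sR$. It does not depend on the order of the letters in a word, and it depends on the phases $\varphi$ only through their total sum. The following substitutions in $\sS_i$ leave it unchanged whenever their letters are defined:
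\begin{gather}
\sU(\ell,\varphi)\sU(\ell',\varphi')=\sU(\ell+\ell',\varphi+\varphi'),\qquad\sU(\ell,\varphi+2\pi)=\sU(\ell,\varphi),\label{r1}\\
\sT(\zeta_1,\zeta_1')\sT(\zeta_2,\zeta_2')=\sT(\zeta_1,\zeta_2')\sT(\zeta_2,\zeta_1'),\label{r2}\\
\sT(\omega,\omega)=\sU(2,0)+z_iw(\omega)\,\sT(\omega+ic,\omega-ic),\qquad\omega\in\RR.\label{r3}
\end{gather}
\end{prop}

{\sl Proof. Step 1: a sum over permutations.} For real words, $\lambda\mapsto\xi$ is the gradient of a uniformly convex function and has bounded derivatives. The function $\Phi_N$ is smooth and vanishes when two of its arguments coincide. Poisson summation therefore gives
\begin{equation}\label{Poi}
Z_N=\frac1{N!}\sum_{m\in\mathbb Z^N}\int_{\RR^N}e^{im\cdot\xi}\,\Phi_N\prod_j\frac{w(\lambda_j)\,d\lambda_j}{2\pi}.
\end{equation}
We take this as the definition whenever $\ell\in\RR$ and $\Im\zeta>0>\Im\zeta'$.

Now realize the words by segments and defects. Give each letter a unit interval of a reference coordinate $x\in[0,n)$, and put the two defects of $\sT$ at the beginning and the middle of its interval. By symmetry we may keep only the identity permutation in $\tilde\psi$ and drop $1/N!$. This gives
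\begin{equation}\label{perm}
Z_N=\sum_{m\in\mathbb Z^N}\sum_{\pi\in S_N}\int dx\prod_jz(x_j)\int_{\RR^N}\prod_{j<k}S(\lambda_j-\lambda_k)^{e_{jk}}\prod_j\frac{w(\lambda_j)g_j(\lambda_j)\,d\lambda_j}{2\pi},
\end{equation}
where $g_j=\Theta^{m_j}\phi_{x_{\pi j}}\tilde\phi_{x_j}$ and $e_{jk}=m_j-m_k+{\bf 1}_{\pi j>\pi k}$.

Call $d_j=x_{\pi j}-x_j+nm_j$ the displacement of particle $j$. The ordering of the positions implies $e_{jk}(d_j-d_k)\ge0$. Moreover, $e_{jk}\ne0$ together with $d_j=d_k$ forces $x_j=x_k$.

Put $\varepsilon_j={\rm sgn}\,d_j$ if $d_j\ne0$. If $d_j=0$, put $\varepsilon_j=-1$ when $x_j$ is a $\zeta$-defect and $\varepsilon_j=1$ otherwise. The table shows that $g_j$ has poles only at points $\zeta'$ if $\varepsilon_j=1$, and only at points $\zeta$ if $\varepsilon_j=-1$. We move the lines of integration simultaneously to
\[
\Im\lambda_j=y_j=\varepsilon_j(A+1)+d_j/(6\beta_2).
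\]
Since $e_{jk}(y_j-y_k)\ge0$, every factor $S^{e_{jk}}$ stays holomorphic and of modulus at most $1$. The resulting integrals make sense for all allowed values of the parameters.

{\sl Step 2: a bound exponential in $N$.} Put $\tau=(\zeta+iA+i)^{-1}$ and $\tau'=(\zeta'-iA-i)^{-1}$, so that
\begin{equation}\label{norm}
\frac{\lambda-\zeta}{\lambda-\zeta'}=\frac{\tau'}{\tau}\cdot\frac{1-\tau(\lambda+iA+i)}{1-\tau'(\lambda-iA-i)} .
\end{equation}
The constant $\tau'/\tau$ and its inverse are bounded on $\Omega_A$. With the defects normalized in this way, $g_j$ is an exponential times at most $C(1+|d_j|)$ factors. Each of these is bounded by $C(1+|\lambda|)$ on the new line.

For $\lambda=u+iy_j$, the product of the exponential and $w$ is at most
\[
C\exp\bigl(-\beta_1u^2+\beta_2y_j^2-\tfrac13y_jd_j+2\epsilon|ud_j|\bigr).
\]
For small $\epsilon$, independent of $A$, we obtain $\int|wg_j|\le Ce^{-\gamma d_j^2}$ with some $\gamma>0$.

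The kernel $\sum_me^{-\gamma(x'-x+mn)^2}$ is bounded, and so is its integral over $x'$. A cycle of $\pi$ of length $k$ therefore contributes at most $nC^k$. Hence $\sum|Z_N|t^N\le(1-Ct)^{-Cn}$ for small $t>0$, that is,
\begin{equation}\label{crude}
|Z_N|\le C^{N+n}.
\end{equation}
In particular $Z_N$ is holomorphic. By (a), each term of \eqref{Poi} depends only on $\Theta_1$ and $\Theta_2$, and on constant factors only through $\Theta$. This gives all the stated invariances of $Z_N$ except \eqref{r3}.

Next we claim that if some letters are replaced by the square bracket in \eqref{Rl}, then
\begin{equation}\label{crude2}
|Z_N|\le C^{N+n}\prod|\zeta_k|^{-2},
\end{equation}
the product being taken over these letters. For each of them introduce $t_k\in[0,1]$ and replace $\tau,\tau'$ by $t_k\tau,t_k\tau'$, keeping the constant in \eqref{norm}. To first order in $t_k$ the factor of the letter is that of
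\[
\sU\bigl(2+it_k(\tau-\tau'),\ -i\log(\tau'/\tau)-t_k(A+1)(\tau+\tau')\bigr).
\]
Adding terms $t_k^2\,O(|\zeta_k|^{-2})$ to these parameters, we arrive at $t_k=1$ at the letter $\sU$ of \eqref{Rl}.

The difference of the two values of $Z_N$ vanishes at $t_k=0$ together with its derivative. For real words this follows from (a) and \eqref{Poi}, and in general by analytic continuation. Differentiating a factor of $g_j$ once or twice in $t_k$ costs $|\zeta_k|^{-1}$ or $|\zeta_k|^{-2}$, times a fixed power of $C(1+|\lambda|)$. By the Leibniz rule, the proof of \eqref{crude} then bounds $\prod_k\partial_{t_k}^2Z_N$ by the right side of \eqref{crude2}. Taylor's formula in each $t_k$ proves the claim.

{\sl Step 3: the effect of repulsion.} We claim that for every $\rho>0$
\begin{equation}\label{super}
|Z_N|\le C_\rho^{\,n}e^{-\rho N}.
\end{equation}

First let the words be real with $\Im\zeta\ge1$, so that $0<(\arg\Theta)'\le Cn$. The Bethe equations imply that an interval $I$ contains at most
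\[
1+\frac1{2\pi}\int_I\Bigl(Cn+\sum_kK(\lambda-\lambda_k)\Bigr)d\lambda
\]
roots. Suppose that $\sum\lambda_j^2/N$ stayed bounded along a sequence of Bethe solutions with $N/n\to\infty$. A limit $\mu$ of the empirical measures would be a probability measure with $\mu\le K*\mu/2\pi$. Both sides have mass $1$, so they are equal. Then $\hat\mu(k)(1-e^{-c|k|})=0$, which is impossible.

Hence $\frac12\beta_1\sum\lambda_j^2\ge\rho N-C_\rho n$ for every $\rho$. We use this to estimate one half of the Gaussian factor in \eqref{Z}. The sum with the other half is bounded by \eqref{crude} for the weight $e^{-\beta_1\lambda^2/2}$ and $z_1=z_2=1$. This proves \eqref{super} for such words.

For arbitrary words, and $|t|\le2$, deform every letter by
\begin{gather*}
\ell(t)=\Re\ell+t\,\Im\ell,\qquad\varphi(t)=\Re\varphi+t\,\Im\varphi,\\
\zeta(t)=\frac{\zeta+\bar\zeta'}2+t\,\frac{\zeta-\bar\zeta'}{2i}+i(3A+1)(1+t^2),\qquad\zeta'(t)=\overline{\zeta(\bar t)} .
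\end{gather*}
At $t=i$ we recover the given words. For real $t$ the words are real with $\Im\zeta\ge1$. On the whole disc \eqref{crude} applies, with larger domains for the parameters. The two-constants theorem in the upper half-disc gives
\[
|Z_N|\le(C^{N+n})^{1-\theta}(C_\rho^{\,n}e^{-\rho N})^\theta
\]
with an absolute constant $\theta>0$. Since $\rho$ is arbitrary, \eqref{super} follows.

Multiply the power $3/4$ of \eqref{crude2} by the power $1/4$ of \eqref{super}, take $\rho$ large, and sum over $N$. This proves \eqref{bound}.

{\sl Step 4: relation \eqref{r3}.} We may assume that the other letters are real, with total factor $\Theta$. Fix $N$. The Bethe equations for $\Theta$ have countably many real solutions, including those with equal roots. By continuity we may assume that $\omega$ occurs in none of them.

Add to part $i$ a site with $\zeta=\bar\zeta'=\omega+iy$, denote its factor by $\theta_y$, and let $y\to+0$. The number of Bethe solutions in $[-r,r]^N$ is $O(r^N)$ uniformly in $y$. So we can pass to the limit in \eqref{Z} term by term.

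Between two roots the phase of $\Theta\theta_y\prod_kS(\cdot-\lambda_k)$ grows by at least $2\pi$. Near $\omega$ the phase of $\theta_y$ grows by less than $2\pi$. Hence roots cannot merge away from $\omega$, and at most two can tend to $\omega$. If two do, then $\theta_y\to1$ at all the roots. In that case, and also if a single root tends to $\omega$ with $\theta_y\to1$, the limit solves the equations for $\Theta$. This contradicts the choice of $\omega$. Two possibilities remain.
\begin{itemize}
\item[(i)] The roots tend to an $N$-particle solution for $\Theta$.
\item[(ii)] One root is $\lambda_1=\omega+O(y)$, and the others tend to an $(N-1)$-particle solution for $\Theta\,S(\cdot-\omega)$. None of these equals $\omega$, again by the choice of $\omega$.
\end{itemize}
By the implicit function theorem each such limit arises exactly once. In case (ii) one uses the variable $(\lambda_1-\omega)/y$.

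In case (i), the components of the vector in which the new site is occupied are $O(\sqrt y)$. These solutions give the first term of \eqref{r3}.

In case (ii), the terms of $\psi$ in which $\lambda_1$ sits on the site are of order $y^{-1/2}$ in norm, and they dominate. Remove the factor belonging to $\lambda_1$ and the common factor $\prod_{j>1}f(\lambda_j,\omega)$. Each remaining particle then acquires the factor $1$, $1/(\lambda-\omega+ic)$ or $S(\lambda-\omega)$, according as it lies before, on or after the site.

Since $\sum_\sigma\prod_{j<l}f(\lambda_{\sigma j},\lambda_{\sigma l})=k!$ for $k$ variables, $k$ particles on the site carry the total weight
\[
k!\prod_{j=0}^{k-1}(2y+jc)\sim2y\cdot(k-1)!\prod_{j=0}^{k-2}(2c+jc).
\]
Thus the normalized vector tends to the Bethe vector of the chain with a site at $\zeta=\omega+ic$, with one more particle in part $i$. That particle contributes $z_iw(\omega)$, and we obtain the second term of \eqref{r3}. This is a form of the recursion of \cite{IK}. \qed

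\section{The asymptotic formula for the generating function\label{S5}}

Take $A=A_0+3$. Consider functions $F$ on commutative words which are holomorphic in the parameters, and extend them linearly. Let $X$ be the Banach space of those with finite norm $\sup C_0^{-k}|F(\sS)|$, the supremum being over all $k$ and all words $\sS$ of $k$ letters $\sU,\sT,\sR$.

Each letter acts on $X$ by insertion into the word, with norm at most $C_0$. By Cauchy's estimates, $\sU$ and $\sT$ are holomorphic in the operator norm. Let ${\cal B}$ be the commutative unital Banach algebra which they generate.

Let $I_w\subset{\cal B}$ be the closed ideal generated by \eqref{r1}--\eqref{r3}, with $w$ in place of $z_iw$. Put ${\cal A}_w={\cal B}/I_w$, with norm $\|\cdot\|_w$. Applying \eqref{bound} in one argument at a time, we see that $Z$ is a bounded bilinear form on ${\cal A}_{z_1w}\times{\cal A}_{z_2w}$, of norm at most $C_0$.

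The generators of $I_w$ depend continuously on $w$. Hence $\|\sS\|_w$ is upper semicontinuous in $w$ for every $\sS\in{\cal B}$. For $x\ge1$ we write $\sU_x$ for a product of letters $\sU(\ell,0)$ of total length $x$.

\begin{lemma}\label{L4}
Let ${\cal A}_w\to{\cal A}'$ be a continuous unital homomorphism into a commutative Banach algebra with only one character. Suppose that $\sU_1$ becomes invertible. Then in ${\cal A}'$
\[
\sU(\ell,\varphi)=e^{-\ell\hat E+iq\varphi},\qquad\sT(\zeta,\zeta')=e^{-2\hat E}\hat a_+(\zeta)\hat a_-(\zeta'),
\]
with $\hat E\in{\cal A}'$ and $q\in\mathbb Z$. The functions $\hat a_\pm$ are holomorphic for $\pm\Im\lambda>-A$ and satisfy \eqref{W}. Moreover $\hat a_\pm\lambda^{\mp q}\to1$ at infinity for $\pm\Im\lambda\ge1-A$.
\end{lemma}

{\sl Proof.} By \eqref{r1} and holomorphy, $\sU=e^{-\ell\hat E+i\hat q\varphi}$ with $e^{2\pi i\hat q}=1$. Since ${\cal A}'$ has one character, $\hat q$ is an integer. Put $t=e^{2\hat E}\sT$. The boundedness of $\sR$ means that
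\begin{equation}\label{tas}
t(\zeta,\zeta')=(\zeta/\zeta')^q\,e^{-i\hat E(1/\zeta-1/\zeta')}+O(|\zeta|^{-3/2}).
\end{equation}
In particular $t$ is invertible outside a proper analytic subset of $\Omega_A$.

By \eqref{r2}, $t=\hat a_+(\zeta)\hat a_-(\zeta')$ on every small bidisc, and the factors are unique up to an invertible constant. They glue because $\Omega_A$ is convex. By \eqref{tas} and Cauchy's estimate, $\hat a_\pm'/\hat a_\pm=\pm q/\lambda+O(|\lambda|^{-3/2})$. This permits the stated normalization. Finally, \eqref{r3} is \eqref{W}. \qed

\medskip
Take ${\cal A}'=\mathbb C$. Every character with $\sU_1\ne0$ satisfies the hypotheses of Lemma~\ref{L1}. If $q=0$ and $\Re E<R_0$, it extends by \eqref{ext} to a solution with energy $E$, and this solution determines the character.

The functions $q$ and $E$ are continuous in the Gelfand topology where $\sU_1\ne0$. By Lemma~\ref{L3}, these solutions are therefore isolated points of the spectrum of ${\cal A}_w$. Let $e_a\in{\cal A}_w$ be the idempotent of the point $a$, given by Shilov's theorem \cite{BD}. If a solution $a$ is not a character, put $e_a=0$.

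\begin{lemma}\label{L5}
The algebra $e_a{\cal A}_w$ is finite-dimensional. If $a$ is nondegenerate, it equals $\mathbb Ce_a$.
\end{lemma}

{\sl Proof.} Let $e_a\ne0$, and apply Lemma~\ref{L4} to ${\cal A}'=e_a{\cal A}_w$. Formula \eqref{Cauchy} holds for $\hat a_\pm$ on the lines $\RR\mp i(A_0+1)$. It shows that $\hat\alpha=(\hat a_+-1,\hat a_--1)$ lies in the projective tensor product $\HH\hat\otimes{\cal A}'$. Therefore
\[
\hat\alpha=\alpha\otimes1+\delta,\qquad\delta=\sum_k\phi_k\otimes r_k,
\]
where $\sum\|\phi_k\|<\infty$ and the $r_k$ are quasinilpotent and tend to zero.

For every $\eta>0$ the elements $r_k/\eta$ generate a bounded semigroup. Hence there is an equivalent unital algebra norm in which all $\|r_k\|\le\eta$ \cite[\S4]{BD}. We may thus assume $\delta$ as small as we wish.

The linear and quadratic parts of ${\cal F}$ extend to $\HH\hat\otimes{\cal A}'$ with the same norms. So the Lyapunov--Schmidt reduction of ${\cal F}=0$ at $\alpha$, including its uniqueness statement, applies to $\hat\alpha$. It expresses $\delta$ as a convergent power series in its finitely many coordinates $t_j\in{\cal A}'$ along $\ker{\cal M}_{aa}$. These coordinates are quasinilpotent and satisfy the reduced analytic equations.

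By Lemma~\ref{L3} the origin is an isolated zero of the reduced equations. By R\"uckert's Nullstellensatz the $t_j$ are nilpotent. Thus all $\hat a_\pm(\lambda)$ lie in a finite-dimensional algebra. So does $\hat E$, by \eqref{tas}. These elements generate ${\cal A}'$. If $\ker{\cal M}_{aa}=0$, then $\delta=0$. \qed

\begin{lemma}\label{L6}
Let $a$ be a solution for $w$ with $\Re E_a<R_0$. For $w'$ near $w$, let $e(w')\in{\cal A}_{w'}$ be the sum of the idempotents of the solutions close to $a$. Then $e(w')$ is the limit, uniformly in $w'$, of a fixed sequence of elements of ${\cal B}$. Consequently the values of $Z$ on such idempotents are holomorphic in $(z_1,z_2,w)$.
\end{lemma}

{\sl Proof.} Let $e\in{\cal B}$ represent $e_a$. By semicontinuity $\|e^2-e\|_{w'}$ is small. So the binomial series for
\[
e'=\tfrac12+\bigl(e-\tfrac12\bigr)\bigl(1+4(e^2-e)\bigr)^{-1/2}
\]
converges uniformly to an idempotent of ${\cal A}_{w'}$. It equals $1$ on exactly those characters for which $e$ is close to $1$.

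As $w'\to w$, every cluster point of characters of ${\cal A}_{w'}$ is a character of ${\cal A}_w$. Hence the characters with $e'=1$ tend to $a$, and by Lemma~\ref{L3} they are solutions close to $a$ in $\HH$. Conversely, characters that tend to $a$ in $\HH$ tend to it on all letters, so they eventually have $e'=1$. Idempotents with the same Gelfand transform coincide, and thus $e'=e(w')$. \qed

\medskip
{\sl Proof of Theorem~\ref{T1}.} Finiteness is contained in Lemma~\ref{L3}. Take $w=w_0$, $z_1=\kappa$, $z_2=1$ and $R_0>|R|+E_b$. The unit of length is arbitrary, so we may assume $x\ge1$.

By Lemma~\ref{L1}, $|\sU_1|<e^{-E_b}$ on the compact set of characters of ${\cal A}_{w_0}$ other than $b$. By the spectral radius formula and Lemma~\ref{L5}, $e^{LE_b}\sU_L\to e_b$ exponentially fast.

The two traces in \eqref{G} are $Z(\sU_x,\sU_{L-x-1})$ and $Z(1,\sU_{L-1})$. We have $Z(1,e_b)\ne0$, since otherwise the pressure would be less than $-E_b$. Therefore the limit exists, and
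\begin{equation}\label{Gom}
G(x)=e^{xE_b}\,\frac{Z(\sU_x,e_b)}{Z(1,e_b)} .
\end{equation}

Phases $\varphi$ can be moved from the first word to the second, where they act trivially on $e_b$. Thus $Z(\cdot,e_b)$ is a bounded functional on the quotient of ${\cal A}_{\kappa w_0}$ by the relations $\sU(\ell,\varphi)=\sU(\ell,0)$. In this quotient every character with $\sU_1\ne0$ has $q=0$.

Hence the spectral radius of $\sU_1\bigl(1-\sum_{\Re p_a\le R}e_a\bigr)$ in the quotient is less than $e^{-R-E_b}$. This gives \eqref{main} with
\begin{equation}\label{Bdef}
B_a(x)=e^{xE_a}Z(\sU_xe_a,e_b)/Z(1,e_b),
\end{equation}
which is a polynomial by Lemmas~\ref{L4} and~\ref{L5}.

The same expansion holds with any word inserted beside $\sU_x$, and words separate the solutions. So the polynomials $B_a$ do not depend on the auxiliary choices of $R_0$, $A$, $\epsilon$ and $C_0$. \qed

\section{The formula for the amplitudes\label{S6}}

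For nondegenerate solutions $a,b$ of the weights $z_1w,z_2w$, consider the identity
\begin{equation}\label{id}
Z(e_a,e_b)\,J_{aa}J_{bb}\,{\cal R}_{ab}{\cal R}_{ba}=Z(1,e_b)\,J_{ab}J_{ba}\,{\cal R}_{aa}{\cal R}_{bb}.
\end{equation}
By \eqref{B2} and \eqref{Bdef} it implies \eqref{B}. By Lemma~\ref{L6} both sides are holomorphic in $(z_1,z_2,w)$. So \eqref{id} propagates along any path of nondegenerate pairs of solutions. We choose $R_0$ larger than $\Re E$ along the path.

\subsection{Small weights}

\begin{lemma}\label{L7}
Identity \eqref{id} holds when $z_1w,z_2w$ are small and $a,b$ are the solutions close to $(1,1)$.
\end{lemma}

{\sl Proof.} At zero weight $Z\equiv1$ on words. By Lemma~\ref{L1} we also have $\|\sU_1^k(1-e_b)\|_0<1/2$ for some $k$. By semicontinuity such a bound persists for small weights. Hence \eqref{Gom} and the limits
\begin{equation}\label{unif}
e^{LE_b}Z(1,\sU_L)\to Z(1,e_b),\qquad e^{xp_a}G(x)\to Z(e_a,e_b)/Z(1,e_b)
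\end{equation}
hold uniformly for small complex weights. Here $G$ is defined by the same ratio of values of $Z$ as before.

We may therefore put $z_1=\kappa z$, $z_2=z$ with $0<|\kappa|<1$, and take the limits $L\to\infty$ and $x\to\infty$ in each Taylor coefficient in $z$ separately. All series below are formal in $z$. The algebra is that of \cite{KKMST,KMS}.

{\sl Step 1: an exact formula.} Put $r(\omega)=\prod_{j=1}^n(\omega-\mu_j)/(\omega-\lambda_j)$ and $\rho=\kappa r^+/r^-$. Let ${\cal W}=\det(I+V_1)\det(I+V_2)\prod_jr^+(\lambda_j)/r^+(\mu_j)$, where
\[
V_1(\omega,\omega')=\frac{r^+(\omega)K_\kappa(\omega-\omega')}{2\pi i\,r(\omega)(\rho(\omega)-1)},\qquad
V_2(\omega,\omega')=\frac{r(\omega)K_{1/\kappa}(\omega-\omega')}{2\pi i\,r^+(\omega)(\rho^{-1}(\omega)-1)},
\]
and $K_\kappa(\omega)=(\omega+ic)^{-1}-\kappa(\omega-ic)^{-1}$. Both operators act on small loops around the points $\lambda_j,\mu_j$. For a function $\Xi(\lambda,\mu)$ set
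\[
{\cal I}_n[\Xi]=\oint\prod_{j=1}^n\frac{e^{ix(\mu_j-\lambda_j)}\,d\mu_j}{2\pi i(\mu_j-\lambda_j)}\;\det\frac1{\mu_j-\lambda_k}\;\Xi(\lambda,\mu),
\]
where the loops surround $\lambda_1,\dots,\lambda_n$. In every Bethe state with the set of roots $\Lambda$,
\begin{equation}\label{fin}
\langle\kappa^{Q_x}\rangle=\frac1{{\det}_\Lambda\bigl(\delta_{\lambda\lambda'}-K(\lambda-\lambda')/\varrho(\lambda')\bigr)}
\sum_n\frac1{n!}\sum_{\lambda_1,\dots,\lambda_n\in\Lambda}\frac{{\cal I}_n\bigl[{\cal W}\prod_j(\rho(\lambda_j)-1)\bigr]}{\prod_ji\varrho(\lambda_j)},
\end{equation}
where $\varrho(\lambda)=L+\sum_{\lambda'\in\Lambda}K(\lambda-\lambda')$.

This finite identity is \cite[eq.~(3.1)]{KMS}, derived in \cite{KKMST}. We have reflected the rapidities and sent to infinity the two auxiliary points, on which it does not depend. For real arguments $|\rho|=|\kappa|$, so the argument of ${\cal I}_n$ is bounded and holomorphic in a strip around $\RR^{2n}$.

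{\sl Step 2: the limit $L\to\infty$.} The sum of a Schwartz function over the $N$-particle Bethe solutions is a sum over distinct lattice values of $\xi_j$. Also $\xi_j=\xi_k$ exactly when $\lambda_j=\lambda_k$. By inclusion--exclusion and Poisson summation on each diagonal, this sum is a polynomial in $L$ plus $O(L^{-\infty})$. The coefficients of the polynomial are tempered distributions.

Let $\mu_L=L^{-1}\sum_\Lambda\delta_\lambda$, and let $\rho_p=-\delta E_b/\delta\log w$. Differentiating the first limit in \eqref{unif} with respect to the weight shows that the normalized average of $\int F\,d\mu_L^{\otimes k}$ tends to $\int F\rho_p^{\otimes k}$ for polynomial $F$. By the preceding paragraph and the density of Hermite functions, this holds coefficientwise in $z$ for every smooth $F$ with polynomially bounded derivatives.

The right side of \eqref{fin} is a power series in $\mu_L$ with kernels of this kind. The terms of degree greater than $N$ contribute $O(1/L)$ to the coefficient of $z^N$. The Yang--Yang equation gives $2\pi\rho_p=\vartheta_b(1+K*\rho_p)$. We obtain
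\begin{equation}\label{ser}
G(x)D_{bb}=\sum_n\frac1{n!}\int_{\RR^n}\frac{d^n\lambda}{(2\pi i)^n}\,{\cal I}_n\Bigl[{\cal W}\prod_jF(\lambda_j)\Bigr],\qquad F=\vartheta_b\,(\rho-1).
\end{equation}

{\sl Step 3: the limit $x\to\infty$.} Expand the determinant in ${\cal I}_n$ over permutations. Each integral over $\mu_j$ is then a divided difference. It involves only real $\mu_j$ between the points $\lambda_k$, so we may regard $\Xi$ as a Schwartz function on $\RR^{2n}$.

For a Fourier mode $e^{i(p\cdot\lambda+q\cdot\mu)}$ of $\Xi$, the divided difference is an integral of an exponential over an interval of length $x+q_j$. Integration over $\lambda$ leaves one such integral for each cycle. Once $x>C(|p|+|q|)$, it equals $x$ minus a piecewise linear function of $p,q$. Hence $\int{\cal I}_n[\Xi]\,d^n\lambda$ is a polynomial in $x$ plus $O(x^{-\infty})$, and the polynomial depends continuously on $\Xi$.

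For the products $\Xi=\prod_jF(\lambda_j)e^{g(\mu_j)-g(\lambda_j)}$ with fixed functions $F$ and $g$, the series is the determinant of the generalized sine kernel. By \cite{GSK,S} its polynomial part is
\[
\exp\Bigl({\cal S}[\nu_F]-\int g'\nu_F\Bigr),\qquad
{\cal S}[\nu]=-ix\!\int\nu+\iint\frac{\nu(\lambda)\nu(\mu)}{(\lambda-\mu_+)^2},\qquad\nu_F=\frac{-1}{2\pi i}\log(1+F).
\]
By polarization, such products determine the answer for all symmetric $\Xi$. The rule is to expand this expression in $F$ and to replace each $g'(\lambda_j)$ by $\partial/\partial\mu_j$ at $\mu=\lambda$.

In \eqref{ser}, $F$ and ${\cal W}$ depend on $\mu$ only through $r$. Write $\log r(\omega)=-\int\sigma(\lambda)\,d\lambda/(\lambda-\omega)$ and regard them as functionals of $\sigma$. Then $-\partial/\partial\mu_j$ becomes $\delta/\delta\sigma(\lambda_j)$, and the polynomial part of \eqref{ser} is
\[
\sum_k\frac1{k!}\int d^k\omega\prod_{j=1}^k\frac\delta{\delta\sigma(\omega_j)}\Bigl[e^{{\cal S}[\nu_F]}\,{\cal W}\prod_{j=1}^k\nu_F(\omega_j)\Bigr]_{\sigma=0}
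=\frac{e^{{\cal S}[\nu]}\,{\cal W}[\nu]}{\det(I-\delta\nu_F/\delta\sigma)} .
\]
This is the Lagrange--Good inversion formula for formal series, in the continuous form of \cite{KKMST}. The right side is evaluated at the formal fixed point $\sigma=\nu=\nu_F$.

Let $r_\pm$ be the boundary values of $r$ on $\RR$. The fixed point equation is $r_+/r_-=(1+\rho Y_b)/(1+Y_b)$. It is solved by $r=a_+/b_+$ above the axis and $r=b_-/a_-$ below it. Then $\rho=Y_a/Y_b$, and $\nu$ is the function in \eqref{B}. The Jacobian is $D_{aa}$, and $i\int\nu=p_a$.

Contracting the loops to the real axis turns $\det(I+V_1)$ and $\det(I+V_2)$ into $D_{ab}$ and $D_{ba}$, because
\[
r_-^{-1}-r_+^{-1}=r_+^{-1}\vartheta_b\,(\rho-1),\qquad r_--r_+=r_+\vartheta_a\,(\rho^{-1}-1).
\]
The remaining factor of ${\cal W}$ is $\exp\bigl(-\iint\nu(\lambda)\nu(\mu)(\lambda-\mu-ic)^{-2}\bigr)$. Thus the second limit in \eqref{unif} has the same Taylor series as \eqref{B}. The restriction on $\kappa$ is removed by analyticity. \qed

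\subsection{Analytic continuation}

{\sl Proof of Theorem~\ref{T2}.} We join $(a,b)$ to the situation of Lemma~\ref{L7}. First keep $a$ fixed and decrease the weight of $b$ from $w_0$ to a very small multiple of $w_0$. The solution $b$ stays nondegenerate. If $\kappa=0$, this completes the proof.

Let $\kappa\ne0$, and let $\CC$ be a contour of $a$. In the Banach space ${\cal Y}=L^1\cap C_0(\CC)$ put $l=\log(1+Y_a)$ and
\[
W_t=(e^{tl}-1)\,e^{-tK*l/2\pi},\qquad t\in\mathbb C,
\]
the convolution being taken along $\CC$. Then $W_0=0$ and $W_1=\kappa w_0$. The function $e^{tl}-1$ solves \eqref{YY} with $W_t$ in place of $w$.

The determinant of the linearized equation is ${\det}_\CC\bigl(I-(1-e^{-tl})K/2\pi\bigr)$. It is entire in $t$ and nonzero at $t=0$ and $t=1$. Choose a path from $1$ to $0$ that avoids its zeros.

The functions $W_t$ need not be weights, but $\EE$ is dense in ${\cal Y}$. Indeed, suppose that a functional on ${\cal Y}$, given by a measure $m$ on $\CC$, annihilates all $e^{-\lambda^2+ik\lambda}$ with $k\in\RR$. Then the Cauchy transform of $e^{-\lambda^2}m$ vanishes on both sides of $\CC$, so $m=0$.

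Hence $W_t$ can be approximated, uniformly near the path, by polynomials
\[
\widetilde W_t=tW_1+t(1-t)\sum_{k=0}^{k_0}t^ku_k,\qquad u_k\in\EE .
\]
By the implicit function theorem, equation \eqref{YY} for $\widetilde W_t$ has a continuous branch of nondegenerate solutions along the path. It leads from $a$ to $(1,1)$.

Meanwhile the second weight is a fixed very small multiple of $\widetilde W_t$, so $b$ stays close to $(1,1)$. Thus \eqref{id} propagates from Lemma~\ref{L7} to the given pair. \qed

\medskip
By the implicit function theorem, the same proof works for all pairs of proportional weights close to $(\kappa w_0,w_0)$.

\medskip
{\sl Proof of Theorem~\ref{T3}.} For $\kappa=0$ the only solution is $(1,1)$, and it is regular. Let $\kappa\ne0$ and put $g=a_+^+a_-^-$. Choose $A_0$ so that $g$ has no zeros on the edges of the strip. Take a slightly narrower strip, containing $|\Im\lambda|\le A_0-1$, with no zeros of $a_\pm$ on its edges. Let $\pi_\pm$ be the monic polynomials formed from the zeros of $a_\pm$ in it.

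We claim that the differential of $(w,\alpha)\mapsto({\cal F},\pi_+,\pi_-)$ is onto when $w$ varies in $\HH$. Take $\delta a_-=0$ and $\delta a_+=\phi a_+\in\HH_+$ with a rational function $\phi$. Its polar parts at the zeros of $a_+$ produce any given $\delta\pi_+$. We have
\[
\delta{\cal F}=\phi\,a_+a_--Y_a\phi^+-g\,\delta w .
\]
Modulo $g$ we have $a_+a_-\equiv1$, and $Y_a\phi^+$ depends only on the polar parts of $\phi$. So for any $\psi\in\HH$ we can choose the jets of $\phi$ at the finitely many zeros of $g$ in such a way that $\phi a_+a_--Y_a\phi^+-\psi$ is divisible by $g$. Then $\delta{\cal F}=\psi$ can be solved for $\delta w\in\HH$. The argument for $\pi_-$ is symmetric, and the claim follows.

The space $\EE$ is dense in $\HH$, and $\partial_\alpha{\cal F}$ is Fredholm. So the differential remains onto when $w$ varies in a suitable finite-dimensional subspace of $\EE$. The solutions near $a$ then form a manifold of the same dimension, on which $(\pi_+,\pi_-)$ is a submersion. By Sard's theorem, for almost every nearby weight all these solutions are nondegenerate and have no resonance between $a_+$ and $a_-$.

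Resonances with $b$ are removed by an arbitrarily small change of $z_2$. Indeed, $b_\pm$ cannot vanish at a fixed point for all $z_2$, because they continue analytically to $1$ at $z_2=0$. Now Theorem~\ref{T2} applies to the perturbed weights, and Lemma~\ref{L6} gives the convergence of \eqref{Bdef}. \qed

\section{Examples\label{S7}}

\subsection{Counting statistics and emptiness formation probability}

Let $\kappa>0$, and let ${\cal P}(h)$ denote the pressure. By Lemma~\ref{L1} the leading solution is the real Yang--Yang solution at the chemical potential $h+T\log\kappa$. It is regular with $\CC=\RR$. Hence, for some $\delta>0$,
\[
G(x)=e^{x[{\cal P}(h+T\log\kappa)-{\cal P}(h)]}\bigl(B+O(e^{-\delta x})\bigr),
\]
where $B$ is given by \eqref{B} on the real axis. This is the analogue of the Akhiezer--Kac formula for the interacting gas.

At $\kappa=0$, $G(x)$ is the probability that $[0,x]$ contains no particles, and the only solution is $a=(1,1)$. Therefore
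\[
G(x)=B\,e^{-x{\cal P}(h)}+O(e^{-Rx})\qquad\mbox{for every }R,
\]
where $B$ is given by \eqref{B} with $w_a=Y_a=0$.

\subsection{The density correlation function}

Let $j(x)$ be the density of particles, and put $\kappa=e^\beta$. Then $\langle j(x)j(0)\rangle=\frac12\partial_x^2\partial_\beta^2G|_{\beta=0}$. The limit in \eqref{Gom} is locally uniform in complex $x$ and $\beta$, so it commutes with these derivatives.

\begin{cor}
Let $a$ run over the solutions for $w_0$ other than $b$. Then $\Re p_a>0$, and for every $R$
\[
\langle j(x)j(0)\rangle=\langle j\rangle^2+\sum_{\Re p_a\le R}C_a(x)\,e^{-xp_a}+O(e^{-Rx})
\]
with polynomials $C_a$. For regular $a$ one has $C_a=\frac12p_a^2\,\partial_\beta^2B_a|_{\beta=0}$.
\end{cor}

{\sl Proof.} The inequality $\Re p_a>0$ is Lemma~\ref{L1}. The functional $\partial_\beta^2Z(\cdot,e_b)|_{\beta=0}$ is bounded on ${\cal B}$. It respects \eqref{r1}, is independent of the phases, and annihilates $I_{w_0}^3$.

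Replacing $I_{w_0}$ by the closure of its cube changes neither the characters nor the nilpotency of $\hat E-E_a$. So the proof of Theorem~\ref{T1} applies to this functional. The remainder can be differentiated in $x$ because $\sU$ is holomorphic in $\ell$.

The term $a=b$ gives $(\partial_\beta p_a)^2=\langle j\rangle^2$. Let $a\ne b$ and $\beta=0$. By \eqref{W}, the vector $(b_+-a_+,\,b_--a_-)$ is annihilated by both ${\cal M}_{ab}$ and ${\cal M}_{ba}$. For regular $a$ this means that $D_{ab}=D_{ba}=0$. Hence $B_a=O(\beta^2)$, which gives the formula for $C_a$. \qed

\end{document}
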